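\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ko}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cala}{\mathcal A}
\newcommand{\calb}{\mathcal B}
\newcommand{\calc}{\mathcal C}
\newcommand{\cald}{\mathcal D}
\newcommand{\calt}{\mathcal T}
\newcommand{\calu}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vect}{\mathrm{vect}}
\newcommand{\svect}{\mathrm{svect}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ev}[1]{\langle #1\rangle}
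\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\thispagestyle{empty}
\vskip 3em
\begin{center}
{\bf\Large Modular categories from three-dimensional\\[4pt] topological field theories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4em

\noindent{\sc Abstract}\\[3pt]
We prove that, in characteristic zero, every three-dimensional topological field theory in the
sense of Atiyah whose state space for the sphere is one-dimensional is of Reshetikhin-Turaev
type. No extension to circles and no factorization axiom is assumed, and anomalies are allowed.
The underlying category is unique. In general it is modular over super vector spaces, and for a
unitary theory it reduces to an ordinary unitary modular category. We deduce that the invariants
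of closed three-manifolds determine a modular category up to an explicit twist by signs. In
particular, two pseudo-unitary fusion categories have the same Turaev-Viro invariants if and
only if they are Morita equivalent.

\newpage

\section{Introduction}

Oriented topological field theories (TFTs) in two dimensions are classified by commutative
Frobenius algebras. In three dimensions the standard examples come from the construction of
Reshetikhin and Turaev \cite{RT,Tu}. Given a modular category $\calc$ with simple objects $X_i$,
it assigns to a closed surface of genus $g$ the space
\begin{equation}
 \bigoplus_{i_1,\dots,i_g}\Hom_\calc\big(\one,X_{i_1}\otimes X_{i_1}^\vee\otimes\cdots\otimes
 X_{i_g}\otimes X_{i_g}^\vee\big).
 \label{eq:intro}
\end{equation}
The value on a three-manifold is obtained by colouring a surgery link with
$\sum_i\dim(X_i)X_i$. The result satisfies Atiyah's axioms \cite{At} up to a scalar anomaly.
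Two basic questions are whether there are other examples, and how much of $\calc$ the theory
remembers.

Answers are known if more is assumed than Atiyah's axioms. A semisimple modular functor, which
comes with labelled boundary circles and a factorization axiom, amounts to a modular category.
This goes back to \cite{MoS,Tu,BK} and was completed by Etingof and Penneys \cite{EP}. Theories
that also assign linear categories to circles are classified by modular categories in
\cite{BDSV}. In both cases the labels or the category on the circle are part of the input.
Theories defined on closed surfaces only have been described by Sawin \cite{Sa2} and Juh\'asz
\cite{Ju} in terms of data in all genera, but these descriptions do not produce a modular
category. As for the second question, the $S$- and $T$-matrices do not determine $\calc$
\cite{MiS}, and finer topological invariants have been proposed, e.g.\ in \cite{BDG,WW}. To our
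knowledge both questions have remained open.

Our starting point is the module Eilenberg-Watts calculus of Fuchs, Schaumann and Schweigert
\cite{FSS1}. It compares coends over a twisted center with coends over the underlying category.
For a fusion category this comparison explains why state-sum theories factorize along circles,
with intermediate states labelled by the Drinfeld center, which depends only on the Morita class
(see also \cite{FSS2}). We prove two converse statements. Factorization along circles is a
consequence of gluing along closed surfaces, and a pseudo-unitary state sum retains the
whole Morita class.

\medskip

Call a TFT \emph{simple} if its state space for $S^2$ is one-dimensional. We allow arbitrary
scalar anomalies, and state spaces may be super vector spaces. The main result is
Theorem \ref{thm:main}: \emph{every simple three-dimensional TFT is given by the
Reshetikhin-Turaev formulas for a unique modular supercategory.} Here a modular supercategory
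is a ribbon fusion category whose transparent objects form the category $\svect$ of super vector
spaces. If it splits as $\calc_0\boxtimes\svect$, the theory is the usual one for the modular
category $\calc_0$. This is always the case for unitary theories, so that \emph{simple unitary
TFTs correspond bijectively to unitary modular categories} (Theorem \ref{thm:unitary}). A
non-split modular supercategory would yield a fusion category without spherical structure
(Proposition \ref{prop:split}). As a by-product, there are only finitely many simple TFTs, up to
scalars, for each dimension of the state space of the torus (Corollary \ref{cor:finite}).

The second question is answered in Theorem \ref{thm:closed}: \emph{the invariants of closed
three-manifolds determine a modular category up to twisting its braiding by the signs of a
$\Z/2$-grading.} This ambiguity disappears when dimensions are positive. Hence the Turaev-Viro
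invariants are a complete Morita invariant of pseudo-unitary fusion categories (Corollary
\ref{cor:TV}).

The proof has three steps. We show that the state space of the torus is a semisimple algebra
(Proposition \ref{prop:torus}), which supplies the labels. Suitably normalized, the labels obey a
rule for reconnecting strands (Lemma \ref{lem:reconnect}), and this rule yields the decomposition
\eqref{eq:intro} (Proposition \ref{prop:fact}). Finally the resulting category of tangles is shown
to be semisimple and to have a modular quotient. Several tools are borrowed. Embeddings of
handlebodies are used as in \cite{Ha,KL,Sa2}, and the surgery colour as in \cite{Li}. Categories
are obtained from closed evaluations as in \cite{BHMV,TW}. Semisimplicity is deduced from the
vanishing of traces of nilpotent endomorphisms, following \cite{Ja}; compare also \cite{EP}.
Modularization is due to \cite{Br,Mu}. The use of closed orbits in Section \ref{sec:closed} is
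modelled on work on semisimple Hopf algebras \cite{DKS,Me}.

\medskip

We use ribbon categories and their graphical calculus as in \cite{Tu,EGNO}. The field $\ko$ is
algebraically closed of characteristic zero, and modular categories are semisimple. Manifolds are
smooth, compact and oriented. $\Bord$ is the symmetric monoidal category of closed surfaces and
three-dimensional cobordisms. Objects of $\vect$ and $\svect$ are finite-dimensional, morphisms in
$\svect$ are even, and $\Pi\in\svect$ is the odd line. As a ribbon category $\svect$ has trivial
twist, so that $\dim\Pi=-1$. In a category containing $\svect$ we write
$\Hom^\bullet(X,Y)=\Hom(X,Y)\oplus\Hom(\Pi\otimes X,Y)$. The symbol $\doteq$ denotes equality of
vectors or of multilinear maps up to a factor in $\ko^\times$.


\section{A calculus of handlebodies}

We begin by turning a TFT into a graphical calculus in the three-sphere. In this calculus the
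anomaly disappears.

\begin{Definition}
A \emph{projective TFT} is a symmetric monoidal functor $Z$ from $\Bord$ to the category obtained
from $\svect$ by identifying morphisms that differ by a factor in $\ko^\times$. It is \emph{simple}
if $Z(S^2)$ has total dimension one.
\end{Definition}

This covers symmetric monoidal functors $\Bord\to\vect$, which we call \emph{anomaly-free}, as well
as the anomalous theories of \cite{Tu,BHMV}. From now on $Z$ is a simple projective TFT.

The cylinder over $S^2$ is obtained by gluing a ball into a three-holed sphere. Hence the two maps
$\ko\to Z(S^2)$ and $Z(S^2)\to\ko$ given by the ball are non-zero, and thus isomorphisms. It
follows that $Z(S^3)\ne0$. It also follows that cutting a cobordism along a sphere and capping with
two balls changes its value only by a non-zero factor. In particular
\begin{equation}
 Z\big(M\#(S^2\times S^1)\big)\doteq Z(M),\qquad Z(S^2\times S^1)\neq0 .
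 \label{eq:sum}
\end{equation}

Let $H_g$ be a ball with $g$ unknotted handles attached side by side on its top, and put
$V_g=Z(\partial H_g)$. Fix a representative $1_g\in V_g$ of $Z(H_g)$, the \emph{vacuum}. It is
non-zero because $H_g$ embeds in $S^3$. A \emph{diagram} in a three-manifold is a finite ordered
family of disjoint orientation-preserving embeddings of handlebodies $H_{g_a}$ into its interior,
called \emph{insertions}, each labelled by a vector in $V_{g_a}$. We put $E=V_1$. An insertion of
$H_1$ is the same as a framed oriented knot coloured by an element of $E$.

For a diagram $D$ in $H_g$, the complement of the insertions gives a map
$\bigotimes_aV_{g_a}\to V_g$, defined up to a scalar. Filling in the handlebodies shows that it sends
$\bigotimes_a1_{g_a}$ to a non-zero multiple of $1_g$. We normalize it so that this multiple is $1$,
and denote its value on the labels by $[D]\in V_g$. In the same way a diagram in $S^3$ has a value
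$\ev D\in\ko$, equal to $1$ if all labels are vacua.

\begin{Lemma}\label{lem:calc}
(i) The values $[D]$ and $\ev D$ are invariant under isotopy, and under reordering of the insertions
up to the Koszul sign. An insertion labelled by the vacuum may be deleted.
\\[2pt]
(ii) A part $D'$ of a diagram that lies in an embedded copy of $H_g$, disjoint from the rest of the
diagram, may be replaced by a single insertion labelled by $[D']$. If it lies in a ball, it may be
replaced by the factor $\ev{D'}$.
\\[2pt]
(iii) Two insertions that form a Heegaard splitting of $S^3$ (slightly shrunk) define a
non-degenerate pairing $V_g\otimes V_g\to\ko$.
\end{Lemma}

\begin{proof}
In (i) and (ii) the maps to be compared come from diffeomorphic cobordisms. So they are
proportional, and they agree on vacua. The case of a ball is $g=0$, where $V_0=\ko 1_0$. In (iii) the
complement is a cylinder, which is the evaluation of a duality in $\Bord$.
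\end{proof}

Let $\omega\in E$ be the vector of a solid torus whose boundary is identified with $\partial H_1$ in
such a way that the longitude of $H_1$ bounds a disc. Colouring a framed link $L$ by $\omega$ then
has the effect of surgery along $L$, up to a non-zero scalar that does not depend on the other
labels. By \eqref{eq:sum} we can normalize $\omega$ so that the $0$-framed unknot coloured by
$\omega$ has value $1$.

For a properly embedded disc $\Delta\subset H_g$ and $y\in E$ define an operator $O_y(\Delta)$ on
$V_g$ as follows. Insert a slightly shrunk copy of $H_g$ labelled by the argument, and add in the
collar a copy of $\partial\Delta$ that is coloured by $y$ and framed along $\partial H_g$.

\begin{Lemma}\label{lem:omega}
(i) Sliding a handle of an insertion over a knot coloured by $\omega$ does not change the value of a
diagram.
\\[2pt]
(ii) The image of $O_\omega(\Delta)$ is spanned by values of diagrams that consist of one insertion
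for each component of $H_g$ cut along $\Delta$, filling that component up to a collar.
\end{Lemma}

\begin{proof}
(i) A regular neighbourhood $N$ of the insertion, the knot and the sliding band is a handlebody, and
it suffices to compare values in $N$. The slide is an isotopy after surgery. So the two values are
proportional as linear functions of the label of the insertion. On the vacuum both equal the value of
the knot alone. This is non-zero, as one sees by embedding $N$ in $S^3$ so that the knot becomes a
$0$-framed unknot.
\\[2pt]
(ii) Surgery on $\partial H_g\times[0,1]$ along $\partial\Delta\times\{\frac12\}$ gives the composite
of two cobordisms. The first attaches a $2$-handle along $\partial\Delta$. The second is its reverse,
which is the complement in $H_g$ of the cut handlebody. Thus $O_\omega(\Delta)$ factors through the
state space of the boundary of the cut handlebody. This space is $V_{g-1}$ or, since $Z$ is monoidal,
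of the form $V_{g'}\otimes V_{g''}$.
\end{proof}


\section{The state space of the torus}

The labels of the category to be constructed will be found in $E$. Taking two parallel copies of the
core of $H_1$ makes $E$ a supercommutative algebra with unit $1=1_1$. Reversing the orientation of
the core gives an involution $y\mapsto\bar y$. Let $(y,z)$ be the value of the positive $0$-framed
Hopf link, which is a non-degenerate pairing by Lemma \ref{lem:calc}(iii). We put
\begin{equation}
 \chi_0(y)=(y,1),\qquad \eps(y)=(y,\omega),
\end{equation}
and write $O_y$ for the operator on $E$ that adds a positive meridian coloured by $y$.

The form $\chi_0$ is the value of the unknot. It is a character of $E$, because parallel $0$-framed
unknots form a split link. Up to a scalar, $\eps(y)$ is the value of $S^2\times S^1$ with $y$ inserted
along a fibre. The complement of two fibres is a cylinder, so the form $\eps(yz)$ is non-degenerate.
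Also $\eps(\omega)\ne0$, since surgery on the Hopf link gives $S^3$. Finally, for even $y$ we have
\begin{equation}
 (z,O_yv)=(zy,v),\qquad y\,\omega=\chi_0(y)\,\omega,\qquad O_\omega\,\omega=\eps(\omega)\,1 .
 \label{eq:E}
\end{equation}
The first identity is an isotopy. The second is a handle slide, and holds for odd $y$ as well. The
third follows from the other two by pairing with $z$. As $\chi_0(\omega)=1$, the element $\omega$ is
an idempotent and $\ko\omega$ is a direct factor of $E$.

\begin{Proposition}\label{prop:torus}
The algebra $E$ is purely even and semisimple.
\end{Proposition}

\begin{proof}
Let $F$ be a torus with one hole. Identify $\partial F\times S^1$ with $\partial H_1$ so that the
factor $S^1$ is the longitude. Then $F\times S^1$ defines a vector $h\in E$ up to a scalar. Cutting
the three-torus along a torus of fibres shows that $h$ can be scaled so that
\begin{equation}
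 \eps(hz)=\str_E(z)\qquad\text{for all }z\in E,
 \label{eq:h}
\end{equation}
where on the right $z$ acts by multiplication. Next take a non-separating simple closed curve
$\gamma$ in $F\times\{\mathrm{pt}\}$, framed along $F$. Its complement in $F\times S^1$ defines an
even map $\varphi\colon E\to E$, again up to a scalar. This map has two properties.

First, $\chi_0\circ\varphi\doteq\eps$. Indeed, applying $\chi_0$ fills in $F\times S^1$ to
$\partial(F\times D^2)$. The surface $F$ is an annulus with core $\gamma$ together with one band.
Hence $\partial(F\times D^2)$ is the connected sum of $S^2\times S^1$, in which $\gamma$ is a fibre
with the product framing, and a second copy of $S^2\times S^1$. Now use \eqref{eq:sum}.

Second, let $y\in E$ be even and nilpotent. Then
\begin{equation}
 \eps\big(h^m\varphi(y)^n\big)=0\qquad\text{for all }m\ge0,\ n\ge1 .
 \label{eq:vanish}
\end{equation}
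Indeed, the left hand side is proportional to the value of $\Sigma\times S^1$, where $\Sigma$ has
genus $m+n$ and $y$ is inserted along $n$ disjoint curves in $\Sigma\times\{\mathrm{pt}\}$. This is
proportional to the supertrace of the corresponding operator on $Z(\Sigma)$. The $r$th power of that
operator is proportional to the one obtained from $y^r$, so the operator is nilpotent.

Decompose $E$ into local algebras $E_j$ with characters $\chi_j$, and let $\mathfrak n$ be the
nilradical of $E$. By \eqref{eq:h} and non-degeneracy, $h\mathfrak n=0$. Hence $\chi_j(h)=0$ unless
$E_j=\ko$. If $E_j=\ko$, then \eqref{eq:h} applied to the unit of $E_j$ gives $\chi_j(h)\ne0$. Let
$J$ be the set of indices with $E_j=\ko$; it contains $0$. By \eqref{eq:h} and \eqref{eq:vanish},
\[
 \sum_{j\in J}\chi_j(h)^{m-1}\,\chi_j(\varphi(y))^n=0\qquad\text{for }m\ge2,\ n\ge1 .
\]
There is a polynomial without constant term that takes the value $1$ at all $\chi_j(h)$ with $j\in J$.
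Therefore $\sum_{j\in J}\chi_j(\varphi(y))^n=0$ for all $n\ge1$. In characteristic zero this forces
$\chi_0(\varphi(y))=0$, that is, $\eps(y)=0$. Since $\eps$ is even, it vanishes on the whole ideal
$\mathfrak n$. Hence $\mathfrak n=0$. In particular there are no odd elements.
\end{proof}

Let $\chi_i$, $i\in I$, be the characters of $E$, and $e_i$ the primitive idempotents, so that
$e_0=\omega$. Define a basis $(u_i)$ of $E$ by $(y,u_i)=\chi_i(y)$. Then $u_0=1$ and $\chi_0(u_i)=1$.
By \eqref{eq:E} we have $O_yu_i=\chi_i(y)u_i$, so $O_{e_i}$ is the projection onto $\ko u_i$. The next
lemma gives the normalization of these vectors that allows one to cut strands.

\begin{Lemma}\label{lem:reconnect}
There are $d_i\in\ko^\times$, unique up to sign, such that the vectors $x_i=d_iu_i$ satisfy
$\eps(x_i\bar x_j)=\delta_{ij}$. For any such choice $\omega=\eps(\omega)\sum_id_ix_i$, and the relation
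\begin{equation}
\begin{tikzpicture}[baseline=-3pt,thick]
 \draw (-.65,0) arc (180:0:.65 and .18);
 \draw[white,line width=4pt] (-.28,.05)--(-.28,.4) (.28,.05)--(.28,.4);
 \draw[->] (-.28,-.8)--(-.28,.8) node[above]{$x_i$};
 \draw[<-] (.28,-.8)--(.28,.8) node[above]{$x_j$};
 \fill[white] (-.36,-.24) rectangle (.36,-.09);
 \draw (-.65,0) arc (180:360:.65 and .18) node[right]{$\omega$};
\end{tikzpicture}
\ =\ \frac{\delta_{ij}}{d_i}\quad
\begin{tikzpicture}[baseline=-3pt,thick]
 \draw[->] (-.28,-.8)--(-.28,-.45) arc (180:0:.28) --(.28,-.8);
 \draw[->] (.28,.8)--(.28,.45) arc (0:-180:.28) --(-.28,.8);
 \node at (.7,.55) {$x_i$};
 \node at (.7,-.55) {$x_i$};
\end{tikzpicture}
\label{eq:reconnect}
\end{equation}
holds in every diagram. Here the framing is the blackboard framing, and the two strands may belong to
the same knot or to different knots.
\end{Lemma}

\begin{proof}
Colour the knots by $u_i$ and $u_j$ for the moment. Let $D$ and $D'$ be the diagrams on the left and
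on the right, without the prefactor. Let $N$ be the union of the displayed ball and of tubular
neighbourhoods of the two arcs that close up the strands outside the ball. It is a handlebody of genus
two, and the circle coloured by $\omega$ is parallel to the boundary of the horizontal disc $\Delta$.
Cutting $N$ along $\Delta$ gives a tubular neighbourhood of the link $D'$. This link has one component
if the strands of $D$ belong to different knots. Otherwise it has two components, and $i=j$.

By Lemma \ref{lem:omega}(ii), the value $[D]$ in $N$ is the value of the link $D'$ with some label $z$
in $E$ or in $E\otimes E$, respectively. Add meridians coloured by $e_i$ and $e_j$ around the two outer
arcs. This does not change $[D]$, and it replaces $z$ by $O_{e_i}O_{e_j}z$ or by
$(O_{e_i}\otimes O_{e_i})z$. Hence $[D]=\delta_{ij}\,c\,[D']$ for a scalar $c$.

To compute $c$, embed $N$ in $S^3$ so that the outer arcs are planar and have the blackboard framing.
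Then $\ev{D'}=1$. In the case of one knot, $D$ is a split union of two unknots, so $c=1$. In the case
of different knots, $\ev D=\eps(u_i\bar u_j)$. Thus $\eps(u_i\bar u_j)=0$ for $i\ne j$, and $c$ equals
$c_i:=\eps(u_i\bar u_i)$ for $i=j$. By non-degeneracy $c_i\ne0$.

Choose $d_i$ with $d_i^2c_i=1$ and pass to the colours $x_i$. In the case of one knot, $D'$ has one more
coloured component than $D$, and the coefficient becomes $d_i^{-1}$. In the other case it has one
fewer, and the coefficient becomes $d_ic_i=d_i^{-1}$. Finally
$\omega=\sum_i\eps(\omega\bar x_i)\,x_i=\eps(\omega)\sum_id_ix_i$ by \eqref{eq:E}.
\end{proof}


\section{A ribbon category of tangles}\label{sec:tangles}

Fix a choice of the $d_i$. We now allow strands to have endpoints. Consider the category whose objects
are pairs $(w,U)$, with $w$ a word in letters $i^+$ and $i^-$, $i\in I$, and $U\in\svect$. A morphism
$(w,U)\to(w',U')$ is a linear combination of configurations that consist of
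\begin{itemize}\itemsep0pt
\item a framed oriented tangle from $w$ to $w'$ in the cube, with components coloured by $I$;
\item disjoint embeddings of handlebodies $H_{g_1},\dots,H_{g_n}$ into its complement;
\item an even linear map $U\to U'\otimes V_{g_1}\otimes\cdots\otimes V_{g_n}$.
\end{itemize}
We impose isotopy, linearity in the last datum, and invariance under simultaneous permutation of the
handlebodies and the tensor factors. The ribbon structures of tangles and of $\svect$ make this a
ribbon category $\widetilde\calt$.

An endomorphism of the unit object is a combination of diagrams in $S^3$, once a closed component of
colour $i$ is regarded as a knot coloured by $x_i$. By Lemma \ref{lem:calc}(ii) evaluation is an algebra
homomorphism $\End(\one)\to\ko$. Call a morphism $f$ \emph{negligible} if $\ev{\tr(f'f)}=0$ for all
$f'$ in the opposite direction. These morphisms form a tensor ideal. Let $\calt$ be the additive and
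idempotent completion of the quotient. It is a ribbon category with $\End^\bullet(\one)=\ko$, so it
contains $\svect$ as a full subcategory of transparent objects. Counting letters with signs gives a
grading of $\calt$ by $\Z^I$.

Let $X_i\in\calt$ be the letter $i^+$. It has dimension $d_i$. For $\ii\in I^g$ put
$X_\ii=X_{i_1}\otimes X_{i_1}^\vee\otimes\cdots\otimes X_{i_g}\otimes X_{i_g}^\vee$. Given
$f\in\Hom^\bullet(\one,X_\ii)$ in $\widetilde\calt$, place $f$ in the ball of $H_g$ and join the $a$th
pair of endpoints by an arc through the $a$th handle. The value of the resulting diagram is a vector
$\cl(f)\in V_g$.

\begin{Proposition}\label{prop:fact}
For every $g$ the map $\cl$ induces an isomorphism
\begin{equation}
 \bigoplus_{\ii\in I^g}\Hom^\bullet_\calt(\one,X_\ii)\ \xrightarrow{\ \cong\ }\ V_g .
\end{equation}
\end{Proposition}

\begin{proof}
The pairing of $\cl(f)$ with a vector inserted in the complementary handlebody is the evaluation of a
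composite $f'f$. By Lemma \ref{lem:calc}(iii), $\cl(f)=0$ if $f$ is negligible.

Conversely, let $\cl(f)=0$ and consider any composite $f'f$ with values in $\svect$. Apply
\eqref{eq:reconnect}, rotated by a quarter turn and read from right to left, to each of the $g$ pairs
of strands between $f$ and $f'$. This replaces the pair by a cap attached to $f$ and a cup attached to
$f'$, encircled together by $\omega$, and produces a factor $d_{i_a}$. The morphism $f$ with its $g$
caps now lies in an embedded copy of $H_g$ that is disjoint from the rest of the diagram. By Lemma
\ref{lem:calc}(ii) the value is zero. So $f$ is negligible, and each summand injects into $V_g$.

Let $\Delta_a$ be the cocore of the $a$th handle. It meets the diagram $\cl(f)$ in one point, so
$O_y(\Delta_a)$ acts on the image of the summand $\ii$ by $\chi_{i_a}(y)$. Hence the sum of the images
is direct.

For surjectivity, regard $v\in V_g$ as a thin insertion in $H_g$. For each $a$ add a knot $K_a$ that runs
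once through the $a$th handle, and a small meridian of $K_a$ inside the ball, both coloured by $\omega$.
By \eqref{eq:E} this multiplies the value by $\eps(\omega)^g\neq0$. Slide the $a$th handle of the
insertion over $K_a$ in the direction that allows it to be pulled back into the ball. Afterwards only
$K_a$ passes through the $a$th handle of $H_g$. Expanding the colours of the $K_a$ in the basis $(x_i)$
expresses $v$ as a sum of vectors $\cl(f)$.
\end{proof}

Every word of degree zero is isomorphic, by a braid, to some $X_\ii$. By duality it follows that all
morphism spaces of $\calt$ are finite-dimensional. For $g=1$ each of the $|I|$ summands is non-zero,
so $\End^\bullet(X_i)=\ko$.

For $W\in\calt$ let $P_W\in\End(W)$ be given by encircling $W$ with $\omega$. It is natural in $W$, and
it is idempotent because $\omega^2=\omega$.

\begin{Lemma}\label{lem:P}
(i) $P_W=\id_W$ if and only if $W$ is transparent.
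\\[2pt]
(ii) If $W$ has degree zero, then the image of $P_W$ lies in $\svect$.
\end{Lemma}

\begin{proof}
(i) Sliding a strand over the circle changes its crossing with the bundle $W$. So the double braiding
of $W$ with any object is the identity on the image of $P_W$. Conversely, $\omega$ is a combination of
the colours $x_i$. If $W$ is transparent the circle can therefore be split off, and it contributes
$\chi_0(\omega)=1$.
\\[2pt]
(ii) We may assume $W=X_\ii$ with $\ii\in I^g$. Regard $P_W$ as a morphism
$p\colon\one\to W\otimes W^\vee$, and note that $W^\vee=X_{\ii'}$ for the reversed sequence $\ii'$. Let
$\Delta\subset H_{2g}$ be the disc that separates the first $g$ handles from the others. Then
$\cl(p)=O_\omega(\Delta)\cl(\mathrm{coev}_W)$. By Lemma \ref{lem:omega}(ii) and Proposition
\ref{prop:fact} for $H_g$, this is a sum of vectors $\cl(f\otimes f')$, with $f$ and $f'$ in the two
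halves of $H_{2g}$. By Proposition \ref{prop:fact} for $H_{2g}$, it follows that $p$ lies in the image of
$\Hom^\bullet(\one,W)\otimes\Hom^\bullet(\one,W^\vee)$. Thus $P_W$ factors through an object of $\svect$.
\end{proof}

Closing an endomorphism $f$ around the solid torus gives a vector $[f]\in E$. It vanishes for negligible
$f$ by Lemma \ref{lem:calc}(iii). For $f\in\End(W)$ we have
\begin{equation}
 [f\otimes f']=[f]\,[f'],\qquad \chi_0([f])=\tr(f),\qquad \eps([f])=\tr(fP_W).
 \label{eq:closure}
\end{equation}
We abbreviate $[W]=[\id_W]$, so that $[X_i]=x_i$.

\begin{Proposition}\label{prop:ss}
The category $\calt$ is semisimple, and its simple objects have non-zero dimension.
\end{Proposition}

\begin{proof}
We show that a nilpotent $f\in\End(W)$ has trace zero. We may assume that $W$ is homogeneous. Tensoring
with a word, whose dimension is non-zero, we may assume that $W$ has degree zero. Then
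$\eps([f])=\tr(fP_W)=0$, because by Lemma \ref{lem:P}(ii) this is the supertrace of a nilpotent linear
map. The same argument applies to $f^{\otimes n}\otimes\id_{X_i\otimes X_i^\vee}$ for $n\ge1$. Since
$(x_i)$ and $(\bar x_i)$ are dual bases for the form $\eps(yz)$, we obtain
\[
 0=\sum_{i\in I}\eps\big([f]^nx_i\bar x_i\big)=\tr_E\big([f]^n\big)=\sum_{j\in I}\chi_j([f])^n
 \qquad\text{for all }n\ge1 .
\]
Hence $\tr(f)=\chi_0([f])=0$.

It follows that the Jacobson radical of each endomorphism algebra consists of negligible morphisms, and
so is zero. An additive idempotent complete category with finite-dimensional semisimple endomorphism
algebras is semisimple abelian \cite[Lemma 2]{Ja}. The identity of a simple object spans its
endomorphisms and is not negligible, so its trace is non-zero.
\end{proof}

In particular no simple object $Y$ is isomorphic to $\Pi\otimes Y$.

\begin{Lemma}\label{lem:simples}
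(i) A transparent simple object $J$ is invertible and has trivial twist. Moreover $[J]=\dim(J)\,1$, and
the self-braiding of $J$ is the scalar $\dim J=\pm1$. If $J$ has degree zero, it is $\one$ or $\Pi$.
\\[2pt]
(ii) Every simple object is isomorphic to $J\otimes X_j$ for a transparent simple object $J$ and a
unique $j\in I$.
\end{Lemma}

\begin{proof}
Encircling acts on a simple object $Y$ by a scalar. So $[Y]$ is a joint eigenvector of the operators
$O_y$, and by \eqref{eq:closure} we get $[Y]=\dim(Y)\,u_j$ for a unique $j$.
\\[2pt]
(i) By Lemma \ref{lem:P}, transparent objects of degree zero lie in $\svect$. This applies to
$J\otimes J^\vee$, and $\Hom^\bullet(\one,J\otimes J^\vee)=\ko$ is even. Hence
$J\otimes J^\vee\cong\one$ and $\dim J=\pm1$. As $P_J=\id$, we have $\chi_j(\omega)=1$ for the index $j$
of $J$, so $j=0$ and $[J]=\dim(J)\,1$. The full twist of $H_1$ along its meridian disc acts on $E$. It
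fixes the vacuum and multiplies $[J]$ by $\theta_J$. Hence $\theta_J=1$. The self-braiding of an
invertible object is $\theta_J\dim J$.
\\[2pt]
(ii) The trace of $P_{Y\otimes X_j^\vee}$ is $\eps([Y]\bar x_j)=\dim(Y)/d_j\ne0$. So
$Y\otimes X_j^\vee$ has a simple summand $J$ with $P_J=\id$, and $J$ is transparent. Then $J\otimes X_j$
is simple and maps non-trivially to $Y$. The index is unique because $[J\otimes X_j]=\pm x_j$.
\end{proof}


\section{Reconstruction of the modular category}

It remains to remove the transparent objects of $\calt$. The odd line cannot be removed in this way,
which leads to the following notion.

\begin{Definition}
A \emph{modular supercategory} is a ribbon fusion category $\calc$ together with a ribbon equivalence
between $\svect$ and the subcategory of transparent objects. It is \emph{split} if it is equivalent to
$\calc_0\boxtimes\svect$ for a modular category $\calc_0$.
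\end{Definition}

The transparent fermion has twist $+1$ here, as in \cite{La}. The super-modular categories used for spin
theories have twist $-1$ instead.

Choose representatives $X_i$ for the simple objects of $\calc$ up to tensoring with $\Pi$. The
\emph{skein space} of $H_g$ is
\begin{equation}
 \Sk_g(\calc)=\bigoplus_{\ii}\Hom^\bullet_\calc(\one,X_\ii).
\end{equation}
Its elements are viewed as ribbon graphs in $H_g$, with one coupon and one strand through each handle.
Every $\calc$-coloured ribbon graph in $H_g$ defines an element of $\Sk_g(\calc)$, by fusing the strands
in each handle. Thus $\Sk_g(\calc)$ does not depend on the representatives. A ribbon equivalence $\Phi$
induces isomorphisms $\Sk_g(\Phi)$, which up to a sign on the odd part depend only on the isomorphism
class of $\Phi$. A diagram $D$ in $S^3$ labelled by elements of the skein spaces is a ribbon graph, and
we denote its evaluation by $\ev D_\calc$. The \emph{Kirby colour} is
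$R=\sum_i\dim(X_i)[X_i]\in\Sk_1(\calc)$.

\begin{Definition}
A \emph{presentation} of $Z$ by $\calc$ is a family of even isomorphisms
$\alpha_g\colon\Sk_g(\calc)\to V_g$ such that $\ev{\alpha(D)}=\ev D_\calc$ for all diagrams $D$ in $S^3$.
\end{Definition}

By its construction \cite[Ch.\,IV]{Tu}, the Reshetikhin-Turaev theory of a modular category $\calc_0$ is
presented by $\calc_0\boxtimes\svect$. Recall also that every connected three-manifold $M$ with boundary
$\bigsqcup_a\partial H_{g_a}$ is obtained from the complement of the insertions of a diagram $D$ in $S^3$
by surgery along a framed link $L$. This is the Lickorish-Wallace theorem, applied after filling in the
boundary.

\begin{thm}\label{thm:main}
Let $Z$ be a simple projective TFT.
\\[2pt]
(i) $Z$ has a presentation $\alpha$ by a modular supercategory $\calc$.
\\[2pt]
(ii) For any two presentations $(\calc,\alpha)$ and $(\calc',\alpha')$ there is a ribbon equivalence
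$\Phi\colon\calc\to\calc'$ with $\alpha_g=\alpha'_g\circ\Sk_g(\Phi)$ for all $g$.
\\[2pt]
(iii) For any presentation and any $M$, $D$ and $L$ as above,
\begin{equation}
 Z(M)\circ\textstyle\bigotimes_a\alpha_{g_a}\ \doteq\ \ev{D\cup L(R)}_\calc
 \label{eq:RT}
\end{equation}
as multilinear forms in the labels of $D$. In particular $\calc$ determines $Z$ up to isomorphism. If
$\calc\simeq\calc_0\boxtimes\svect$, then $Z$ is the Reshetikhin-Turaev theory of $\calc_0$.
\end{thm}

\begin{proof}
(i) Let $\Lambda$ be the group of isomorphism classes of transparent simple objects of $\calt$ of
dimension $+1$. By Lemma \ref{lem:simples}(i) the degree embeds $\Lambda$ into $\Z^I$, so $\Lambda$ is free
abelian. All twists and self-braidings on $\Lambda$ are trivial. Pointed braided categories are classified
by their self-braidings \cite{JS}. Hence there are representatives $J_\lambda$ and isomorphisms
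$J_\lambda\otimes J_\mu\cong J_{\lambda+\mu}$ that are unital, associative and commutative. Let $\calc$ be
the de-equivariantization \cite{Br,Mu}. It has the same objects as $\calt$, and
\begin{equation}
 \Hom_\calc(X,Y)=\bigoplus_{\lambda\in\Lambda}\Hom_\calt(X,J_\lambda\otimes Y).
 \label{eq:deeq}
\end{equation}
It is a ribbon category, and $\calt\to\calc$ is a faithful ribbon functor. For homogeneous $X$ and $Y$ at
most one summand in \eqref{eq:deeq} is non-zero. So simple objects stay simple, $\calc$ is semisimple, and
its simple objects are the $\Lambda$-orbits of those of $\calt$. By Lemma \ref{lem:simples} they are
represented by the $X_i$ and the $\Pi\otimes X_i$, without repetition, and the only transparent ones are
$\one$ and $\Pi$. Thus $\calc$ is a modular supercategory.

As $X_\ii$ has degree zero, $\Hom_\calc^\bullet(\one,X_\ii)=\Hom_\calt^\bullet(\one,X_\ii)$. Let $\alpha_g$
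be the isomorphism of Proposition \ref{prop:fact}. In a diagram in $S^3$, replace each insertion labelled
by $\cl(f)$ by the coupon $f$ and its closing arcs. By Lemma \ref{lem:calc}(ii) this does not change the
value. The result is a closed ribbon graph with coupons in $\calt$, and by the definition of $\calt$ its
value is its evaluation in $\calt$. This equals its evaluation in $\calc$.

\smallskip\noindent
(ii) It suffices to compare the presentation just constructed with an arbitrary one $(\calc',\alpha')$. By
Lemma \ref{lem:calc}(iii), $\alpha'$ preserves vacua and values of diagrams in handlebodies, since both can
be tested by evaluations in $S^3$. The basis vectors $[X']$ of $\Sk_1(\calc')$ are joint eigenvectors for
encircling. So the representatives can be indexed by $I$ in such a way that
$\alpha'[X'_i]=\dim(X'_i)\,u_i$, and then $X_0'$ is $\one$ or $\Pi$. Encircling by $\omega$ acts on $X_j'$
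by $\chi_j(\omega)=\delta_{j0}$. Its trace on $X_i'\otimes X_i'^\vee$ is therefore $1$, which means that
$\dim(X_i')^2\,\eps(u_i\bar u_i)=1$. Replacing $X_i'$ by $\Pi\otimes X_i'$ where necessary, we obtain
$\dim X_i'=d_i$ and $\alpha'[X_i']=x_i$.

Colouring strands by the $X_i'$ and replacing insertions by skein elements defines a ribbon functor
$F\colon\widetilde\calt\to\calc'$. For $f\in\Hom^\bullet(\one,X_\ii)$ it satisfies $\alpha'(F(f))=\cl(f)$.
By Proposition \ref{prop:fact} and duality, $F$ descends to $\calt$ and is fully faithful on objects of
any fixed degree. So $F$ sends simple objects to simple objects, and every simple object of $\calc'$ is in
its image. Consequently $F(J_\lambda)$ is transparent and simple of dimension $1$, that is,
$F(J_\lambda)\cong\one$. These isomorphisms are compatible with the tensor product up to a symmetric
$2$-cocycle on $\Lambda$, which is a coboundary because $\Lambda$ is free. After rescaling them, $F$
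extends along \eqref{eq:deeq} to a ribbon functor $\Phi\colon\calc\to\calc'$. It is bijective on classes of
simple objects, hence an equivalence. The identity $\alpha'(F(f))=\cl(f)$ gives
$\alpha_g=\alpha_g'\circ\Sk_g(\Phi)$.

\smallskip\noindent
(iii) By the proof of (ii) and Lemma \ref{lem:reconnect}, $\alpha_1(R)=\sum_id_ix_i\doteq\omega$. As $\omega$
implements surgery, this gives \eqref{eq:RT}. By duality in $\Bord$ and monoidality, the values on connected
manifolds with incoming boundary only determine $Z$.
\end{proof}

For a theory without anomaly the scalars are determined as well.

\begin{cor}\label{cor:af}
Let $Z$ be simple and anomaly-free, and take $1_g=Z(H_g)$. Then $\cald:=Z(S^3)^{-1}$ satisfies
$\cald^2=\sum_id_i^2$ and $\cald=\sum_id_i^2\theta_{X_i}^{\pm1}$, and the left hand side of \eqref{eq:RT}
equals $\cald^{-1-|L|}\,\ev{D\cup L(R)}_\calc$, where $|L|$ is the number of components of $L$.
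\end{cor}

\begin{proof}
The vector of the surgery solid torus is $a\,\alpha_1(R)$ for some $a\in\ko^\times$. So the left hand side of
\eqref{eq:RT} is $Z(S^3)\,a^{|L|}\ev{D\cup L(R)}_\calc$. Put $d=\sum_id_i^2$. Lemma \ref{lem:reconnect} and
$\chi_0(\omega)=1$ give $\eps(\omega)=1/d$, so the Hopf link coloured by $R$ has value $d$. Surgery on the Hopf
link and on the $\pm1$-framed unknots gives $S^3$, whence $a^2d=1$ and $a\sum_id_i^2\theta_{X_i}^{\pm1}=1$.
Surgery on the $0$-framed unknot gives $1=Z(S^2\times S^1)=Z(S^3)\,a\,d$. Thus $Z(S^3)=a$.
\end{proof}

\begin{cor}\label{cor:finite}
(i) The group of families of even automorphisms of the spaces $V_g$ that preserve all values $\ev D$ is finite.
\\[2pt]
(ii) For each $r$ there are only finitely many isomorphism classes of simple projective TFTs whose state space
for the torus has dimension $r$.
\end{cor}

\begin{proof}
(i) Such a family turns a presentation into another one, so it is induced by an autoequivalence of $\calc$. A
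fusion category has only finitely many tensor autoequivalences up to isomorphism \cite[Thm.\,2.31]{ENO1}.
\\[2pt]
(ii) The category $\calc$ has $2r$ simple objects. There are finitely many braided fusion categories of any
given rank \cite{JMNR}, and each has finitely many ribbon structures.
\end{proof}

We next examine the role of $\svect$. For a $\Z/2$-grading $s$ of a modular category $\calc_0$, the
\emph{sign twist} $\calc_0^s$ is the subcategory of $\calc_0\boxtimes\svect$ with simple objects
$X\boxtimes\Pi^{s(X)}$. It has the same tensor product and twist as $\calc_0$. Its braiding is multiplied by
$(-1)^{s(X)s(Y)}$ and its dimensions by $(-1)^{s(X)}$.

\begin{Proposition}\label{prop:split}
(i) For modular categories $\calc_0$ and $\calc_0'$, there is a ribbon equivalence
$\calc_0\boxtimes\svect\simeq\calc_0'\boxtimes\svect$ if and only if $\calc_0'$ is equivalent to a sign twist
of $\calc_0$.
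\\[2pt]
(ii) A modular supercategory is split if and only if it has a spherical structure in which $\Pi$ has dimension
$+1$. In particular it is split if it is pseudo-unitary.
\\[2pt]
(iii) If there is a non-split modular supercategory, then there is a fusion category without spherical structure.
\end{Proposition}

\begin{proof}
(i) Under an equivalence, $\calc_0'$ becomes a subcategory that contains exactly one of $X\boxtimes\one$ and
$X\boxtimes\Pi$ for each simple $X\in\calc_0$. Closure under tensor products says that this choice is a grading.
The converse is clear.
\\[2pt]
(ii) Two spherical structures differ by the signs of a $\Z/2$-grading. If $\Pi$ is odd for this grading, then the
even part $\calc_0$ is modular and $\calc\simeq\calc_0\boxtimes\svect$. The converse is clear. A pseudo-unitary
category has a spherical structure with positive dimensions \cite[Prop.\,8.23]{ENO1}.
\\[2pt]
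(iii) Let $\mathcal S$ be the integer spin part of the $SU(2)$ category at level $6$. Its object $\psi$ of spin
$3$ is invertible and transparent, with self-braiding $-1$. The universal grading of $\mathcal S$ is trivial, so
its pivotal structure is unique, and $\dim\psi=1$. The object $\Pi\boxtimes\psi$ generates a transparent copy of
$\mathrm{Rep}(\Z/2)$ in $\calc\boxtimes\mathcal S$. The de-equivariantization contains $\calc$ and $\mathcal S$ as
fusion subcategories, with $\Pi\cong\psi$. A spherical structure on it would restrict to one on $\calc$ with
$\dim\Pi=1$.
\end{proof}

Let now $\ko=\mathbb C$. Call $Z$ \emph{unitary} if its state spaces are purely even and can be given inner
products, compatibly with disjoint unions up to scalars, such that $Z(W^\dagger)\doteq Z(W)^\dagger$. Here
$W^\dagger$ is the cobordism $W$ with reversed orientation and direction.

\begin{thm}\label{thm:unitary}
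A simple projective TFT is unitary if and only if it is the Reshetikhin-Turaev theory of a unitary modular
category. This category is unique up to ribbon equivalence.
\end{thm}

\begin{proof}
The theory of a unitary modular category is unitary by \cite[Sect.\,IV.11]{Tu}. Uniqueness follows from Theorem
\ref{thm:main}(ii) and Proposition \ref{prop:split}(i), since a non-trivial sign twist has a negative dimension.

Let $Z$ be unitary, and scale the inner products so that the vacua have norm one. Let $\rho$ be the reflection of
$H_g$ in the plane that contains the cores of the handles. The mirror image of an insertion is made
orientation-preserving by composing with $\rho$. Define a bilinear form $\beta(v',v)$ on $V_g$ by the following
diagram. Place $H_g$, labelled by $v$, below a horizontal plane, and its mirror image, labelled by $v'$, above it.
Encircle each handle together with its mirror image by $\omega$. After surgery the complement is the cylinder over
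$\partial H_g$, with its ends identified by the reflection \cite[Sect.\,IV.2]{Tu}. So $\beta$ is non-degenerate, and
we can define an antilinear bijection $v\mapsto v^*$ by $\beta(v^*,v')=\langle v|v'\rangle$.

Unitarity for the cobordism $H_g$ shows that $1_g^*=1_g$. Let $M$ have incoming boundary only. Its mirror image is
obtained by gluing cylinders to $M^\dagger$. Hence its value on labels $v_a^*$ is proportional to the complex
conjugate of the value of $M$ on the $v_a$. Comparing on vacua, we obtain $\ev{D^*}=\overline{\ev D}$, where $D^*$
is the mirror image of $D$ with starred labels. By Lemma \ref{lem:calc}(iii) it follows that $v^{**}=v$, and that
$[D^*]=[D]^*$ for diagrams in $H_g$.

In particular $u_i^*$ is a joint eigenvector for encircling with $\chi_0(u_i^*)=1$. So it equals $\bar u_j$ for some
$j$. As $\eps(u_i^*u_i)=\beta(u_i^*,u_i)>0$, Lemma \ref{lem:reconnect} gives $j=i$ and $\eps(u_i\bar u_i)>0$. Choose
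$d_i>0$. Then $x_i^*=\bar x_i$.

All $V_g$ are even, so $\calt=\calt_0\boxtimes\svect$, where $\calt_0$ is generated by the words. For a morphism
$f$ between words, define $f^\dagger$ by reflecting in a horizontal plane, reversing all strands, starring the
labels and conjugating the coefficients. Since $x_i^*=\bar x_i$, this conjugates closed evaluations. So it descends
to an antilinear involution that is compatible with the ribbon structure. For $f\colon\one\to X_\ii$, the
reconnection used in the proof of Proposition \ref{prop:fact} gives
\[
 f^\dagger f=d_{i_1}\cdots d_{i_g}\;\beta\big(\cl(f)^*,\cl(f)\big),
\]
which is positive for $f\ne0$. Bending and braiding the endpoints, we get $\tr(f^\dagger f)>0$ for every non-zero
morphism between words. Thus $\calt_0$ is a unitary ribbon category, and its simple objects have positive dimension.
The group $\Lambda$ therefore consists of all transparent simple objects of $\calt_0$. Divide the isomorphisms
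$J_\lambda\otimes J_\mu\cong J_{\lambda+\mu}$ by their norms to make them unitary; they remain associative and
commutative. Then the de-equivariantization $\calc_0$ of $\calt_0$ is a unitary modular category, and
$\calc=\calc_0\boxtimes\svect$.
\end{proof}

\begin{Remark}
(i) An anomaly-free TFT for which the algebra $Z(S^2)$ is semisimple is a direct sum of simple ones \cite{Sa1}. This
includes all unitary anomaly-free theories, which are thus classified by the results above. We make no claim about
theories with non-semisimple $Z(S^2)$, or about positive characteristic.
\\[2pt]
(ii) We do not decide whether non-split modular supercategories exist; by Proposition \ref{prop:split}(iii) this is
tied to \cite[Question 4.8.3]{EGNO}. Nor do we construct a TFT from a non-split one. For constructions of TFTs in which
transparent objects of dimension $-1$ are allowed, see \cite{DR}.
\end{Remark}


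\section{Invariants of closed three-manifolds}\label{sec:closed}

By Theorem \ref{thm:main}(ii), a TFT determines its modular supercategory. We finally show that the numbers it assigns
to closed manifolds are already enough.

Let $\calb$ be the category of weighted cobordisms between surfaces with Lagrangian subspaces \cite[Sect.\,IV.9]{Tu}. It
is a rigid symmetric monoidal category, and $\Bord$ is equivalent to its quotient by the group $\Z$ of weights, which we
regard as automorphisms of the empty surface. A modular category $\calc$ with a square root $\cald$ of its global
dimension defines a symmetric monoidal functor $\calb\to\vect$. We denote its values on closed weighted three-manifolds
by $\tau_{\calc,\cald}$.

\begin{thm}\label{thm:closed}
Let $\calc$ and $\calc'$ be modular categories. Then $\tau_{\calc,\cald}=\tau_{\calc',\cald'}$ if and only if
$\cald=\cald'$ and $\calc'$ is ribbon equivalent to a sign twist of $\calc$. In particular, a modular category over
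$\mathbb C$ with positive dimensions is determined, among such categories, by its invariants of closed three-manifolds.
\end{thm}

\begin{proof}
A category and its sign twists have the same Kirby colour in $\calc\boxtimes\svect$, and hence the same invariants. For
the converse write $\tau$ for the common invariant. Its value on $S^3$ gives $\cald=\cald'$. Let $Z\colon\calb\to\vect$ be
the functor of $(\calc,\cald)$. We will show that $Z$ is isomorphic to a functor $Z_0$ that is constructed from $\tau$
alone. The same then holds for the functor of $(\calc',\cald')$, and the claim follows from Theorem \ref{thm:main}(ii) and
Proposition \ref{prop:split}(i).

\smallskip
\emph{Construction of $Z_0$.} Linearize $\calb$, divide by the morphisms that are negligible with respect to $\tau$, and
take the additive and idempotent completion $\calu$. Before the idempotent completion, each endomorphism algebra is the
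quotient of a finite-dimensional algebra of matrices, its image under $Z$, by the radical of the trace form. So it is
semisimple, and its idempotents lift to idempotent matrices. Thus $\calu$ is a semisimple rigid symmetric category in
which all dimensions are non-negative integers. By \cite[Thm.\,7.1]{De} it is Tannakian. It is an increasing union of a
sequence of finitely generated subcategories. Each of them has a fibre functor over $\ko$ that is unique up to
isomorphism, so these combine to a fibre functor on $\calu$.

Let $Z_0\colon\calb\to\vect$ be the composite, and let $G$ be the automorphism group of the fibre functor. Then $Z_0$ has
closed values $\tau$, and its values on cobordisms span all $G$-equivariant maps between state spaces. Categorical
dimensions are values of $\tau$, so $Z$ and $Z_0$ have state spaces of the same dimensions. In particular $Z_0$ defines a
simple projective TFT. The group $G(\ko)$ acts faithfully on the family of spaces $V_g=Z_0(\partial H_g)$ and preserves
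the values of all diagrams. By Corollary \ref{cor:finite}(i), $G$ is finite.

\smallskip
\emph{Comparison with $Z$.} Identify $Z(\partial H_g)$ with $V_g$ linearly. Fix $n$, put
$\Gamma_n=\prod_{g\le n}\mathrm{GL}(V_g)$, and let $G_n\subset\Gamma_n$ be the image of $G$. Let $T$ be a finite set of
morphisms of $\calb$ between disjoint unions of surfaces $\partial H_g$ with $g\le n$. The values of $Z$ and $Z_0$ on $T$
are points $z$ and $z_0$ of a direct sum $A_T$ of tensor representations of $\Gamma_n$. By the first fundamental theorem of
invariant theory, the invariant polynomials on $A_T$ are spanned by complete contractions. On both $z$ and $z_0$ a complete
contraction gives the value of $\tau$ on one and the same closed weighted manifold. So $z$ and $z_0$ have the same
invariants.

The coordinate ring of $\Gamma_n/G_n$ is finitely generated. It is spanned by the functions $\gamma\mapsto\ell(\gamma t)$,
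where $t$ is a $G_n$-invariant mixed tensor and $\ell$ is a linear form. Each such $t$ is a linear combination of values of
$Z_0$. Hence for all sufficiently large $T$ the map $\Gamma_n/G_n\to A_T$, $\gamma\mapsto\gamma z_0$, is a closed embedding.
The orbit of $z_0$ is then the unique closed orbit with these invariants, so it lies in the closure of the orbit of $z$. Its
dimension is $\dim\Gamma_n$, whereas the boundary of any orbit has smaller dimension. So the two orbits coincide.

The elements of $\Gamma_n$ that carry $z_0$ to $z$ therefore form a non-empty finite set. As $n$ and $T$ increase, these sets
form an inverse system, whose limit is non-empty. An element of the limit is a monoidal isomorphism $Z_0\cong Z$.
\end{proof}

The sign twist cannot be omitted. A pointed modular category with two simple objects and its non-trivial sign twist have the
same invariants, but their generators have dimensions $1$ and $-1$.

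\begin{cor}\label{cor:TV}
Two pseudo-unitary fusion categories over $\mathbb C$, equipped with their positive spherical structures, have the same
Turaev-Viro invariants on all closed three-manifolds if and only if they are Morita equivalent.
\end{cor}

\begin{proof}
The Turaev-Viro invariant of $\cala$ equals $\tau_{\mathcal Z(\cala),\dim\cala}$, and the latter does not depend on the weight
\cite[Ch.\,17]{TV}. The center $\mathcal Z(\cala)$ has positive dimensions, and such a spherical structure is unique. By
Theorem \ref{thm:closed}, the invariants of $\cala$ and $\cala'$ thus agree if and only if their centers are braided
equivalent. By \cite[Thm.\,3.1]{ENO2} this holds if and only if $\cala$ and $\cala'$ are Morita equivalent.
\end{proof}

\begin{Remark}
For the category of vector spaces graded by a finite group $K$, the Turaev-Viro invariant of a connected manifold $M$ is
$|\Hom(\pi_1M,K)|/|K|$. Two finite groups therefore receive the same number of homomorphisms from the fundamental group of every
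closed oriented three-manifold if and only if the representation categories of their Drinfeld doubles are braided equivalent.
\end{Remark}

\newpage

\end{document}
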